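\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fr}{\operatorname{Fr}}
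\numberwithin{equation}{section}

\begin{document}

\title{A GIT interpretation of the K-stable limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A degenerating family of polarized manifolds has a limit in the sense of
Geometric Invariant Theory for each power $m$ of the polarization in
which it is Chow semistable. These limits need not stabilize. We show
that, for Fano and Calabi-Yau families with a K-stable klt limit, they
converge to that limit as $m\to\infty$. For any degeneration of K-stable
Fano manifolds, we show that the normalized order of vanishing of the
invariants of the Chow form converges to half the excess of the CM degree
over that of the K-semistable filling.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\pi:\X\to B$ be a flat morphism from a normal complex projective
variety to a smooth projective curve, let $\LL$ be an ample line bundle
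on $\X$, and fix a point $0\in B$. We assume that the generic fibre
$(X,L)$ is smooth and geometrically connected of dimension $n\geq1$, that
the fibre $X_0$ is a normal variety with klt singularities, and that
$$
K_\X\sim_\QQ\lambda\LL\qquad\text{near }X_0 .
$$
The family is Fano if $\lambda<0$ and Calabi-Yau if $\lambda=0$. The case
$\lambda>0$ is also allowed. Let $O=\SO_{B,0}$, with parameter $t$ and
fraction field $K$. Put $V=L^n$, $R_m=H^0(\X_O,m\LL)$ and $N_m=\rk R_m$.
We replace $\LL$ by a multiple, so that $R=\bigoplus R_m$ is generated in
degree one and $L$ separates $2$-jets.

A basis $s_1,\dots,s_N$ of $H^0(X_0,j\LL)$ defines a \emph{basis divisor}
$\frac1{jN}\sum\operatorname{div}(s_i)$. Let $\delta_j$ be the least log
canonical threshold of these divisors, and let $\delta=\lim\delta_j>0$.
The fibre $X_0$ is K-semistable if $\delta+\lambda\geq0$, and K-stable if
$\delta+\lambda>0$. For Fano varieties this agrees with the definition by
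test configurations (\cite{FO,BJ,LXZ}). For $\lambda\geq 0$ the strict
inequality always holds.

Geometric Invariant Theory proposes other limits for the same family. A
\emph{weighted basis} of $R_m$ is an $O$-basis $(s_i)$ together with
rational numbers $a_i$ with $\min a_i=0$. After a base change, the
sections $t^{a_i}s_i$ embed $X$ in $\PP^{N_m-1}$, and we can take the
limit cycle at $t=0$. We call the weighted basis an \emph{$m$-GIT model}
if this cycle is Chow semistable. These are the semistable reductions
which are equivariant for the Galois group of the base change, and they
exist whenever $X$ is Chow semistable (Proposition \ref{git}).

There are three ways to measure how far an $m$-GIT model is from $\X$.
The first is the mean weight
$$
w=\frac{1}{mN_m}\sum a_i .
$$
The second uses the components $E$ of the special fibre of the normalized
family. Each one gives a valuation $v_E=\ord_E/\ord_E(t)$ of $\CC(\X)$,
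and carries a fraction $p_E$ of the degree of the limit cycle. We get a
probability measure $\mu=\sum p_E[v_E]$ on the Berkovich space of $X$. The
third uses the Chow form $\Ch_m$ of $\X_O$, written in an $O$-basis of
$R_m$ and scaled to be integral and not divisible by $t$. We set
$$
\iota_m(\X)=\frac{1}{(n+1)m^nV}\;\min_f\frac{\ord_t f(\Ch_m)}{\deg f}\; ,
$$
where $f$ runs over the homogeneous $\SL_{N_m}$-invariants of positive
degree.

\begin{thmA}
Assume that $X_0$ is K-stable. Then $m$-GIT models exist for $m\gg0$. For
any choice of them, as $m\to\infty$,
\begin{enumerate}
\item the mean weight $w$ tends to $0$;
\item the measure $\mu$ tends weakly to the Dirac mass at $\ord_{X_0}$;
\item $\iota_m(\X)$ tends to $0$.
\end{enumerate}
\end{thmA}

The valuation $\ord_{X_0}$ determines $\X_O$, so the K-stable limit is
recovered from the GIT models. In the Fano case the third statement also
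holds for strictly semistable limits.

\begin{thmB}
Assume that $\lambda<0$, that $X$ is K-stable and that $X_0$ is
K-semistable. Then $m$-GIT models exist for $m\gg0$, their mean weights
are bounded, and $\iota_m(\X)\to0$.
\end{thmB}

A K-semistable filling always exists after base change (\cite{LXZ}).
Hence Theorem B gives the limit of $\iota_m$ for every normal degeneration
of K-stable Fano manifolds: it is half the excess of the normalized CM
degree (Corollary \ref{cm}).

The question comes from the work of G\'omez, Sols and Zamora \cite{GSZ}.
They prove that Kempf's maximally destabilizing filtration \cite{Ke} in
the $m$-th GIT problem for sheaves is, for $m\gg0$, the Harder-Narasimhan
filtration. They propose to find the intrinsic structures of other moduli
problems in the same way, and identify the dependence on $m$ as the main
obstacle. For moduli of varieties this dependence does not go away. A
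point of multiplicity greater than $(n+1)!$ makes a variety Chow unstable
for all large $m$ (\cite{Mu}), and klt singularities can have arbitrarily
large multiplicity. Wang and Xu \cite{WX} show that the GIT limits of
canonically polarized families need not stabilize; see also
\cite[\S3.1]{Od}. Theorem A replaces stabilization by convergence.

For a \emph{fixed} filling, the Chow heights of Bost and Zhang
(\cite{Bo,Zh}) converge to the CM degree by Riemann-Roch
(\cite{WX,Od}). The difference here is that we minimize over all fillings
first, and the minimizers have unbounded complexity as $m$ grows. These
minimizers are the non-Archimedean balanced metrics studied by Fang
\cite{Fa} and, for totally degenerate abelian varieties, by Goto
\cite{Go}. So Theorem A is a non-Archimedean counterpart of Donaldson's
theorem \cite{Do} on the convergence of balanced metrics. The minimizing
properties of K-stable Fano fillings are studied in \cite{BX,Fr}. The
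related comparison of Kempf's destabilizers with those of K-stability is
the subject of \cite{Ya,LSY}.

The proof is algebraic. It rests on two inequalities for incomplete linear
series, both obtained by reduction modulo $p$. Proposition \ref{entropy}
bounds the mean log discrepancy of the components of a GIT limit. It is
the point where Kneser's theorem on sumsets enters. Proposition
\ref{sharp} is a uniform one-sided Riemann-Roch formula with the correct
second term. The use of Frobenius powers to compare lengths with
multiplicities is classical in connection with Lech's inequality (see
\cite{DH} for a recent instance). Approximation by multiplier ideals is
taken from \cite{BFJ,BBJ}, and the use of relative basis divisors from
\cite{BX}.

We do not treat polarizations which are not proportional to the canonical
class in the above sense. In Theorem B we do not identify the limit of the
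measures.

\section{A theorem by Mumford}

A \emph{model} is a normal projective variety with a birational morphism
to $\X$ which is an isomorphism on the generic fibre. We identify
$\QQ$-Cartier divisors with their pullbacks. A divisor is \emph{vertical}
if it is supported over $0$, and $F$ denotes the fibre over $0$. For a
vertical $\QQ$-Cartier divisor $D$ on a model we always write $P=\LL-D$,
and similarly for $D'$, $D_l$. We define
$$
e(D)=\frac{\LL^{n+1}-P^{n+1}}{(n+1)V}
=\frac{1}{(n+1)V}\sum_{j=0}^nD\cdot P^j\cdot\LL^{n-j},
\qquad I(D)=\frac{D\cdot P^n}{V}\;.
$$
For an $O$-lattice $W$ in $R_m\otimes K$, let $[R_m:W]$ be its index. It
is the length of $R_m/W$ if $W\subset R_m$. On a suitable model, $W$
generates a line bundle $mP=m(\LL-D)$, and we say that $D$ is the divisor
of $W$. We put
$$
w(W)=\frac{[R_m:W]}{mN_m},\qquad h(W)=m\,\big(w(W)-e(D)\big).
$$
We call $h$ the \emph{height}.

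Let $\X_k$ be the normalization of $\X$ after adjoining $t^{1/k}$. It
satisfies our assumptions, with the same special fibre. A weighted basis
spans a lattice $\langle t^{a_i}s_i\rangle$ on $\X_k$ for $k$ divisible
enough. We define its invariants $w,e,I,h$ by dividing those of this
lattice by $k$.

The Chow form $\Ch_m(u)$ is a polynomial in the coefficients of $n+1$
linear forms $\sum_i u_{ji}s_i$, of total degree $(n+1)m^nV$. In the
coordinates $t^{a_i}s_i$ it becomes $\Ch_m(t^au)$. We use the following
form of Mumford's calculation of the Chow weight
(\cite[\S2]{Mu}, \cite[\S1]{Zh}, \cite[Proposition 1]{WX}).

\begin{thm}\label{mumford}
The least order in $t$ of a coefficient of $\Ch_m(t^au)$ is
$(n+1)m^{n+1}V\,e$.
\end{thm}

\begin{prop}\label{git}
\begin{enumerate}
\item For a fixed basis, $e$ is a concave increasing function of $a$, and
$h$ is convex and vanishes at $a=0$.
\item We have $h\geq-\iota_m(\X)$, with equality exactly for the $m$-GIT
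models. In particular these have $h\leq0$.
\item If $X$ is Chow semistable, there is an $m$-GIT model.
\item If $X$ is Chow unstable, there are weighted bases with $h\leq0$ and
$w$ arbitrarily large.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{mumford}, $e$ is a minimum of increasing affine functions
of $a$. This gives (1). Let $\Ch'$ be the primitive multiple of
$\Ch_m(t^au)$. Its reduction is the Chow form of the limit cycle. For a
homogeneous invariant $f$,
\begin{equation}\label{invariants}
\ord_tf(\Ch')=\ord_tf(\Ch_m)+(n+1)m^nV\deg(f)\,h ,
\end{equation}
and (2) follows.

For (3), semistable reduction \cite[Lemma 5.3]{Mu} gives a lattice with
semistable limit over some field $K'=\CC((t^{1/k}))$. By (1) and
\eqref{invariants}, $h$ extends to a convex function on the Bruhat-Tits
building of $\SL_{N_m}(K')$, which is minimal at this lattice. It is
Galois invariant, so it is also minimal at the circumcentre of the Galois
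orbit. As $h$ is rational and piecewise affine, it is minimal at some
rational fixed point. A fixed point is given by an invariant norm. The
decomposition into eigenspaces shows that such a norm is induced from
$R_m\otimes\CC((t))$. It is then diagonal in some $O$-basis of $R_m$.

For (4), Kempf's theorem \cite[Theorem 4.2]{Ke} gives a destabilizing
one-parameter subgroup defined over $K$. Choose an $O$-basis adapted to
its flag, and let $a$ be a large multiple of its weights, shifted to have
minimum zero.
\end{proof}

\begin{dfn}
A lattice $W\subset R_m$ is \emph{admissible} if $W\not\subset tR_m$ and
$h(W)\leq1$.
\end{dfn}

\begin{lem}\label{round}
Take a weighted basis with $h\leq0$, a rational number
$0\leq\theta\leq1$ and an integer $k\geq1$. The sections
$t^{\lceil k\theta a_i\rceil/k}s_i$ span an admissible lattice $W$ on
$\X_k$, with
$$
k\theta w\leq w(W)\leq k\theta w+1/m,\qquad h(W)\leq k\theta h+1 .
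$$
\end{lem}

\begin{proof}
By convexity the weights $\theta a$ have height at most $\theta h$.
Passing to $\X_k$ multiplies all invariants by $k$. Rounding up does not
decrease $e$, and increases $mw$ by at most $1$.
\end{proof}

\section{Nef models}

We say that $D$ is a \emph{nef model} if $P$ is semiample over $B$. The
divisor of a lattice is a nef model. If $D\leq TF$, then
$P+TF=\LL+(TF-D)$ is nef, as we see by testing on curves contained in
fibres and on the other curves separately. Let $\mathcal N(C)$ be the set
of nef models with $D\geq-CF$ and $e(D)\leq C$.

We recall the Hodge index theorem for fibres. If $\Omega$ is a product of
$n-1$ relatively nef classes, the form $-\Theta\cdot\Theta'\cdot\Omega$ is
positive semidefinite on vertical divisors. The next estimates are
standard in pluripotential theory (cf. \cite{BBGZ,BFJ}).

\begin{lem}\label{hodge}
\begin{enumerate}
\item The function $e$ is increasing and convex on nef models. If
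$D\geq0$, then $I\leq(n+1)e$. If moreover $\ord_{X_0}D=0$, then
$I-e\geq e/n$.
\item If $D_0,\dots,D_n\in\mathcal N(C)$, then
$|D_0\cdot P_1\cdots P_n|\leq C'$.
\item Let $D,D',D_1,\dots,D_n\in\mathcal N(C)$. Assume that
$\Theta=D-D'\geq0$ and $\Theta\cdot P^n\leq\varepsilon\leq1$. Then
$\Theta\cdot P_1\cdots P_n\leq C'\varepsilon^{1/2^n}$.
\end{enumerate}
The constant $C'$ depends only on $C$, $n$ and $V$.
\end{lem}

\begin{proof}
(1) The first two derivatives of $e$ in a direction $\Theta$ are
$\Theta\cdot P^n/V$ and $-n\Theta^2\cdot P^{n-1}/V$. The numbers
$D\cdot P^j\cdot\LL^{n-j}/V$ increase with $j$ from $\ord_{X_0}D$ to $I$,
and their mean is $e$.

(2) Adding $CF$, we may assume $D_i\geq0$. Their mean $\bar D$ has bounded
$e$, hence bounded $\bar D\cdot\bar P^n$. All terms in the expansion of
this product are nonnegative.

(3) Put $S=(P+P')/2$ and $b_j=-\Theta^2\cdot P_1\cdots P_j\cdot S^{n-1-j}$.
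The numbers $\Theta\cdot P^{n-j}\cdot P'^j$ are nonnegative and decrease
with $j$. Hence $\Theta\cdot S^n\leq\varepsilon$ and $b_0\leq\varepsilon$.
With $U=P_{j+1}-S$ and $\Omega=P_1\cdots P_j\cdot S^{n-2-j}$,
$$
b_{j+1}-b_j=\Theta\cdot U\cdot P\cdot\Omega-\Theta\cdot U\cdot P'\cdot\Omega .
$$
By Cauchy-Schwarz and (2), each term is $O(b_j^{1/2})$. So
$b_j=O(\varepsilon^{1/2^j})$. Now replace the factors of $\Theta\cdot S^n$
by $P_1,\dots,P_n$ one at a time. By Cauchy-Schwarz again, step $j+1$
changes the product by $O(b_j^{1/2})$.
\end{proof}

For a vertical prime divisor $E$ on a model, let $a(E)$ be its log
discrepancy for the pair $(\X,X_0)$. It is nonnegative by inversion of
adjunction \cite[Theorem 5.50]{KM}. For a smooth model $\Y$, let
$\Delta_\Y$ be the part of $K_\Y-K_\X$ over $0$. Then
$a(E)=\ord_E\Delta_\Y+1-\ord_EF\leq\ord_E\Delta_\Y$ for $E\subset\Y$. The
\emph{entropy} of a nef model is
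$$
\Ent(D)=\frac1V\sum_Ea(E)\,(P^n\cdot E)\geq0 .
$$

Let $D$ be a nef model and let $U\subset H^0(jP)$ be an $O$-lattice.
Choose an $O$-basis $(s_i)$ of $R_j$ such that $U=\langle t^{c_i}s_i\rangle$.
Its basis divisor $\Gamma=\frac{1}{jN_j}\sum\operatorname{div}(s_i)$
satisfies
\begin{equation}\label{basis}
\ord_E\Gamma\geq\ord_E\big(D-w(U)F\big)\qquad\text{for all vertical }E.
\end{equation}

\begin{lem}\label{delta}
If $D$ is a nef model on a smooth model $\Y$, then
$\Delta_\Y\geq\delta\,(D-e(D)F)$.
\end{lem}

\begin{proof}
Take $U=H^0(jP)$ with $j$ large and divisible. Then $\Gamma$ restricts to
a basis divisor of $X_0$. By inversion of adjunction
$a(E)\geq\delta_j\ord_E\Gamma$. Use \eqref{basis} and let $j\to\infty$, so
that $w(U)\to e(D)$.
\end{proof}

\section{Frobenius powers}

Here we prove the two lemmas in characteristic $p$ which are needed in the
next section. We write $q$ for a power of $p$.

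Let $Y$ be a smooth geometrically integral variety of dimension $d$ over a
field $k$ of characteristic different from $2$. Let $A$ be a line bundle
with sections $f_i,g_i$, for $1\leq i\leq d$. They define a rational map
$x:Y\dashrightarrow(\PP^1)^d$, with $x_i=f_i/g_i$, and a section
$$
\omega=\bigwedge_i(g_i\,df_i-f_i\,dg_i)\in H^0(Y,K_Y+2dA).
$$
We say that these pencils are \emph{good} if, over $\bar k$ and outside a
subset of codimension two, $x$ is defined and is either \'etale or a fold.
A fold is a map given in formal coordinates by $(y_1^2,y_2,\dots,y_d)$.
The ramification divisor $\Sigma=\operatorname{div}\omega$ is then reduced.

If $A$ separates $2$-jets, general pencils are good. Indeed, at a given
point, the pencils for which $x$ is undefined, or is neither \'etale nor a
fold, form a set of codimension at least two. Also, $\omega$ does not
vanish at a given point for general pencils.

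In characteristic $p$ we put
$\xi_\alpha=\prod_if_i^{\alpha_i}g_i^{q-1-\alpha_i}$ for
$\alpha\in\{0,\dots,q-1\}^d$.

\begin{lem}\label{monomials}
Let $M$ be a line bundle on $Y$ and let $(s_i)$ be a basis of $H^0(Y,M)$.
\begin{enumerate}
\item If $x$ is generically \'etale, the sections $s_i^q\xi_\alpha$ of
$qM+(q-1)dA$ are linearly independent.
\item If the pencils are good, their span contains every section which
vanishes to order $q$ along $\Sigma$.
\item If the pencils are good, the order of an element of the span along a
component of $\Sigma$ is even or at least $q$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $k=\bar k$. Let $\Fr$ be the $q$-th power Frobenius. The
monomials $\xi_\alpha$ form a basis of $\Fr_*\SO(q-1,\dots,q-1)$ on
$(\PP^1)^d$. Hence they form a basis of $\Fr_*\SO_Y((q-1)dA)$ where $x$ is
\'etale. So any section of $qM+(q-1)dA$ is uniquely
$\sum u_\alpha^q\xi_\alpha$, where the $u_\alpha$ are rational sections of
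$M$, regular on the \'etale locus. This gives (1).

At a fold, in a suitable trivialization, the expressions with regular
$u_\alpha$ form the subring $k[[y_1^2,y_1^q,y_2,\dots,y_d]]$. This gives
(3). The subring contains $y_1^qk[[y]]$. So for a section as in (2) the
$u_\alpha$ are regular outside codimension two, and hence everywhere.
\end{proof}

In the next lemma, $O$ is the local ring of a smooth curve over an
algebraically closed field $\kappa$ of characteristic
$$
p>c_n:=2^{n+2}\,n!\;.
$$
Let $Z$ be normal, projective and flat over $O$, of relative dimension $n$.
Let $E$ be a component of multiplicity one of the special fibre, with
local ring $\fo$. Let $\fo_q\subset\fo$ be the subring generated by $O$
and the $q$-th powers. Take $x_1,\dots,x_n\in\fo$ such that the relative
form $dx_1\wedge\dots\wedge dx_n$ has finite order $j_E$ along $E$. We put
$$
\fo_q[x]=\bigoplus_{\alpha\in\{0,\dots,q-1\}^n}\fo_q\,x^\alpha\subset\fo .
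$$
Let $M$ be a globally generated line bundle on $Z$ with
$d_E=M^n\cdot E>0$, and let $s_0$ generate $M$ at the generic point of
$E$. Assume that a resolution $E_0$ of $E$ has a flag
$E_0\supset E_1\supset\dots\supset E_n$ of smooth irreducible
subvarieties, with $E_i\in|M|_{E_{i-1}}|$ for $0<i<n$ and $E_n$ a point.

\begin{lem}\label{kneser}
Let $\rho\geq0$ be an integer with $c_n\rho<(q-1)j_E$. Consider the
sections $s\in H^0(Z,qM)$ with $t^\rho s/s_0^q\in\fo_q[x]$. Their
restrictions to $E$ form a space of dimension at most $d_Eq^n/(2\,n!)$.
\end{lem}

\begin{proof}
Let $G_\rho\subset\kappa(E)$ be the image of $\fo\cap t^{-\rho}\fo_q[x]$.
It is a vector space over $\kappa(E)^q$, and
$G_\rho G_{\rho'}\subset G_{\rho+\rho'}$.

We first show that $G_\tau=\kappa(E)$ implies $\tau\geq(q-1)j_E$. Choose
\'etale coordinates $y_1,\dots,y_n$ of $\fo$ over $O$, so that
$\fo=\fo_q[y]$. Let $J=\det(\partial x_i/\partial y_j)$, which has order
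$j_E$. For a rational function $u$, let $T_x(u)$ be the coefficient of
$(x_1\cdots x_n)^{q-1}$ in its expansion over the fraction field of
$\fo_q$, and define $T_y$ in the same way. The Cartier operator does not
depend on coordinates (\cite[\S1.3]{BK}), which means that
$$
T_y(uJ)=J^q\,T_x(u).
$$
If $G_\tau=\kappa(E)$, Nakayama's lemma gives $t^\tau\fo\subset\fo_q[x]$.
Take $u=t^{\tau+j_E}(y_1\cdots y_n)^{q-1}/J$, which lies in $t^\tau\fo$.
We get $t^{\tau+j_E}\in J^q\fo$, so $\tau\geq(q-1)j_E$.

Let $\nu:\kappa(E)^*\to\ZZ^n$ be the valuation of the flag, and let
$S_\rho\subset(\ZZ/q)^n$ be the image of $\nu(G_\rho\setminus0)$. Then
$S_\rho+S_{\rho'}\subset S_{\rho+\rho'}$. Elements whose values are
different modulo $q$ are independent over $\kappa(E)^q$, and
$[\kappa(E):\kappa(E)^q]=q^n$. So the first step shows that
$S_{c_n\rho}\neq(\ZZ/q)^n$.

Kneser's theorem \cite[Theorem 5.5]{TV} says that
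$|S+S'|\geq|S|+|S'|-|H|$ in a finite abelian group, where $H$ is the
stabilizer of $S+S'$. A proper subgroup of $(\ZZ/q)^n$ has at most
$q^n/p<q^n/c_n$ elements. If $|S_\rho|\geq2q^n/c_n$, each addition of
$S_\rho$ would therefore add at least $q^n/c_n$ elements until the group
is filled. Then $S_{c_n\rho}$ would be the whole group. Hence
$|S_\rho|<2q^n/c_n$.

By the choice of the flag, a nonzero section of $qM$ on $E_0$ has
$0\leq\nu_i\leq q$ for $i<n$ and $0\leq\nu_n\leq qd_E$. So each class
modulo $q$ contains at most $2^{n-1}(d_E+1)\leq2^nd_E$ values. The
dimension of a space of sections is the number of its values. In our case
it is at most $2^nd_E\,|S_\rho|\leq d_Eq^n/(2\,n!)$.
\end{proof}

We will apply these lemmas to one lattice at a time, by \emph{reduction
modulo $p$}. The finitely many varieties, maps and sections involved are
defined over a finitely generated ring. We specialize to a general
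geometric closed point, whose characteristic is large and depends on the
lattice. This preserves smoothness, normality, irreducible components and
their multiplicities, ampleness, base point freeness and goodness of
pencils. It also preserves intersection numbers, and the finitely many
orders of vanishing, direct images and indices under consideration. We
then let $q\to\infty$. The error terms in $q$ may depend on all the data.

\section{Properties of admissible lattices}

In this section $C$ denotes constants which depend only on $(\X,\LL)$.

\begin{prop}\label{entropy}
Every lattice $W\subset R_m$, with divisor $D$, satisfies
$$
\frac{1}{2c_n}\Ent(D)\leq h(W)+C\,(1+w(W)).
$$
\end{prop}

\begin{proof}
Fix $r_0$ with $r_0K_\X\sim r_0\lambda\LL$ over $O$, and put
$c=r_0(\lambda+2n)$. Consider $n$ pencils $(f_i,g_i)$ in the $\CC$-span of
a fixed basis of $R_1$. Using relative differentials, they give a section
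$\sigma=\omega^{r_0}\in R_c$. As the pencils vary, these sections have no
common zero on $X$. So the ideal which they generate contains some power
$t^{C_0}$. We claim that $W'=W\cdot R_c$ satisfies
\begin{equation}\label{claim}
[R_{m+c}:W']\geq\frac{m^nV}{n!}\Big(m\,e(D)+\frac{\Ent(D)}{2c_n}-C_0\Big).
\end{equation}

Let $Z$ be a model on which $W$ generates $M=mP$. Passing to $\X_k$
multiplies the index, $e(D)$, $\Ent(D)$ and $C_0$ by $k$. For the entropy
this is the logarithmic ramification formula. So we may assume that the
special fibre of $Z$ is reduced. Choose the pencils general. Then they are
good on $X$, and $x$ is generically \'etale on $X_0$. For every component
$E$ of the special fibre of $Z$, the $g_i$ generate $\LL$ at the generic
point of $E$, and $\ord_E\sigma\leq C_0$. Since $\omega$ is regular on
$\X_O$, we have $j_E\geq a(E)$. On the components with $d_E>0$ we choose
flags by Bertini's theorem. Now reduce modulo $p$.

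Take a basis $(s_i)$ of $R_{m+c}$ such that $W'=\langle t^{b_i}s_i\rangle$.
Let $\mathcal R$ and $\mathcal W$ be the $O$-modules spanned by the
sections $s_i^q\xi_\alpha$ and $t^{qb_i}s_i^q\xi_\alpha$ respectively. By
Lemma \ref{monomials}(1), applied to the smooth locus of $X_0$, the
$s_i^q\xi_\alpha$ are independent modulo $t$. So $\mathcal R$ is saturated
in the module of all sections, and
$[\mathcal R:\mathcal W]=q^{n+1}[R_{m+c}:W']$. Put
$\zeta=\sigma^q(g_1\cdots g_n)^{q-1}$. By Lemma \ref{monomials}(2),
applied to $X$, and by saturation, $\zeta R_{qm}\subset\mathcal R$. Hence
the lattice
$$
U_1=t^{qC_0}\{s\in R_{qm}:\zeta s\in\mathcal W\}
$$
satisfies
\begin{equation}\label{upper}
[R_{qm}:U_1]\leq q^{n+1}[R_{m+c}:W']+qC_0N_{qm}.
\end{equation}

Fix $E$, and let $s_0$ and $s_1$ be local generators of $M$ and $c\LL$.
An element of $\mathcal W$, divided by
$(s_0s_1)^q(g_1\cdots g_n)^{q-1}$, lies in $\fo_q[x]$. Also
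$(t^{C_0}s_1/\sigma)^q\in\fo_q$. It follows that
$$
s/s_0^q\in\fo_q[x]\qquad\text{for all }s\in U_1\text{ and all }E.
$$
In particular $U_1$ is contained in $U=H^0(Z_O,qM)$.

Let $\bar U_\rho$ be the image of $U\cap t^{-\rho}U_1$ in $U/tU$. By the
theory of elementary divisors,
$[U:U_1]=\sum_{\rho\geq0}\operatorname{codim}\bar U_\rho$. The fibre is
reduced, so $U/tU$ embeds in $\bigoplus_EH^0(E,qM)$. The summands have
dimension $d_Eq^n/n!+O(q^{n-1})$, and
$\dim U/tU=\sum_E d_Eq^n/n!+O(q^{n-1})$. By Lemma \ref{kneser},
$$
\operatorname{codim}\bar U_\rho\geq
\sum_{E:\;c_n\rho<(q-1)j_E}\frac{d_Eq^n}{2\,n!}-O(q^{n-1}).
$$
Sum over the $O(q)$ values of $\rho$ for which the sum is not empty. Since
$\sum d_Ej_E\geq m^nV\Ent(D)$, we obtain
$$
[U:U_1]\geq q^{n+1}\,\frac{m^nV}{n!}\,\frac{\Ent(D)}{2c_n}-O(q^n).
$$
Asymptotic Riemann-Roch gives $[R_{qm}:U]=(qm)^{n+1}Ve(D)/n!+O(q^n)$.
Compare with \eqref{upper}, divide by $q^{n+1}$ and let $q\to\infty$. This
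proves \eqref{claim}.

It remains to pass from $W'$ to $W$. The Hilbert function of a graded
quotient of a polynomial ring in $N_1$ variables satisfies
$(j+1)H(j+1)\leq(j+N_1)H(j)$. To see this, pass to a monomial ideal, and
count the pairs of standard monomials $z^\beta$, $z_iz^\beta$ with
$|\beta|=j$, with weight $\beta_i+1$. Apply this to the quotients of the
$t$-adic filtration of $R/WR$. We get
$$
[R_{m+c}:W']\leq\Big(1+\frac Cm\Big)[R_m:W]
\leq\frac{m^nV}{n!}\,(m+C')\,w(W).
$$
Together with \eqref{claim}, this is the statement.
\end{proof}

\begin{cor}\label{bounds}
An admissible lattice satisfies
$$
w-1/m\leq e\leq C(1+w),\qquad \Ent\leq C(1+e),\qquad I-e\geq e/n .
$$
\end{cor}

\begin{proof}
We have $e=w-h/m$ and $-C(1+w)\leq h\leq1$. The last inequality is Lemma
\ref{hodge}(1).
\end{proof}

The bound on the entropy allows us to approximate $D$ by divisors whose
complexity does not depend on $m$. Fix a smooth model $\Y_0$, with a very
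ample divisor $A_0$ whose restriction to $X$ is a multiple of $L$. Fix a
multiple $H$ of $A_0$ such that $H-K_{\Y_0}-(n+1)A_0$ is ample. Over $O$ we
can write $H\sim l_0\LL-D_H$, with $-CF\leq D_H\leq0$.

Let $\mathfrak b\subset\SO_{\Y_0}$ be the base ideal of $W\subset R_m$,
which is cosupported over $0$. For $l\geq1$, let
$\fa_l=\J(\mathfrak b^{l/m})$ be the multiplier ideal. On a model where
$\fa_l$ becomes $\SO(-C_l)$, we define
$$
D_l=\frac{C_l+D_H}{l+l_0}\;.
$$

\begin{lem}\label{approx}
Let $W$ be admissible.
\begin{enumerate}
\item $D_l$ is a nef model, and $-CF\leq D_l\leq D$.
\item $(D-D_l)\cdot P^n\leq C(1+e(D))/l$.
\item $D_l\leq T_l\,(1+e(D))F$, where $T_l$ does not depend on $m$ or $W$.
\item For fixed $l$ and bounded $e(D)$, the ideals $\fa_l$ form a bounded
family.
\end{enumerate}
\end{lem}

\begin{proof}
By Nadel vanishing and Castelnuovo-Mumford regularity,
$\fa_l\otimes\SO(l\LL+H)$ is globally generated over $O$
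(\cite[\S9.4]{La}). For every $E$,
$$
l\ord_ED-a(E)-C\ord_EF\;\leq\;\ord_E\fa_l\;\leq\; l\ord_ED .
$$
The first inequality comes from the definition of the multiplier ideal,
because $a(E)$ and the log discrepancy over $\Y_0$ differ by at most
$C\ord_EF$. The second holds because $\mathfrak b^l\subset\fa_l^m$ by
subadditivity (\cite[Theorem 9.5.20]{La}). We get (1). We also get
$(D-D_l)\cdot P^n\leq C(1+I+\Ent)/l$, and (2) follows from Corollary
\ref{bounds}.

Let $E$ be a component of the special fibre of the normal model on which
$P_l$ is relatively ample. Then $P_l^n\cdot E\geq(l+l_0)^{-n}$. The divisor
$D_l+CF$ is effective, and by Lemma \ref{hodge}(1) its product with $P_l^n$
is at most $(n+1)V(e(D)+C)$. So the inequality (3) holds along each such
$E$. The divisor $D_l=\LL-P_l$ is nef over that model. By the negativity
lemma \cite[Lemma 3.39]{KM}, the inequality holds everywhere.

Multiplier ideals are integrally closed. So (3) gives $t^N\in\fa_l$ with
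$N$ bounded. Then $\fa_l$ is determined by a subspace of the fixed
finite-dimensional space $H^0(\Y_{0,O},l\LL+H)/t^N$. This gives (4).
\end{proof}

Put $d=n+1$. A \emph{polarized model} is a pair $(\Y,A)$, where $\Y$ is a
smooth model and $A$ is a very ample divisor such that $A$ separates
$2$-jets, $A|_X$ is a multiple $a_0L$ of $L$, and $G=K_\Y+dA$ is very
ample. We write $\Sigma$ for the class $K_\Y+2dA$. In a bounded family of
polarized models, $a_0$ and the intersection numbers of $\LL$, $A$, $K_\Y$
are bounded. Moreover, over $O$ the classes $A$, $G$, $\Sigma$ are bounded
multiples of classes $\LL-D''$, with $D''$ in a fixed set $\mathcal N(C)$.

\begin{prop}\label{sharp}
Let $(\Y,A)$ vary in a bounded family of polarized models, and fix
positive integers $C_1$ and $T$. Let $W\subset R_m$ be a lattice with
$e(D)\leq C_1$. Let $D'$ be a nef model with $-C_1F\leq D'\leq D$ and
$D'\leq TF$. Then, uniformly in these data,
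$$
2h(W)\geq\frac{\Delta_\Y\cdot P^n}{V}+\lambda\big(I(D)-e(D)\big)
-\frac{\Sigma\cdot(P'^n-P^n)}{V}-O(1/m).
$$
\end{prop}

\begin{proof}
By Lemma \ref{hodge}(2), all intersection numbers of
$P,P',\LL,F,A,G,\Sigma$ are bounded. We have $G|_X\sim_\QQ\gamma L$ with
$\gamma=\lambda+da_0$, and we assume $m>\gamma$. Put $M=mP$. Let
$\mathcal W$ be the vector bundle on $B$ which agrees with $\pi_*(m\LL)$
away from $0$ and has stalk $W$ at $0$. We will bound $\chi(B,\mathcal W)$.

Let $Z\to\Y$ be a smooth model on which $D$ and $D'$ are defined. Choose
$d$ general pencils in $|A|$, on the total space $\Y$. They are good. Their
ramification divisor $\Sigma$ contains no component of the fibre over $0$,
and no image of an exceptional divisor of $Z\to\Y$. So its pullback to $Z$
is its strict transform, which we also call $\Sigma$. Reduce modulo $p$.

By Lemma \ref{monomials}(1), the rule
$(u_\alpha)\mapsto\sum u_\alpha^q\xi_\alpha$ defines an injection of sheaves
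on $B$,
$$
\mathcal W^{\oplus q^d}\longrightarrow\Fr_*\pi_*\SO_Z\big(qM+(q-1)dA\big).
$$
Let $\mathcal S$ be the subsheaf of elements whose image vanishes to order
$q$ along $\Sigma$, and let $\mathcal Q$ be the quotient. Then
\begin{equation}\label{split}
q^d\chi(\mathcal W)=\chi(\mathcal S)+\chi(\mathcal Q).
\end{equation}

\emph{The subsheaf.} Put $\mathcal E_q=\pi_*\SO_Z(q(M-G)-dA)$. As
$\Sigma\sim G+dA$, the sheaf $\mathcal S$ embeds in $\Fr_*\mathcal E_q$. By
Lemma \ref{monomials}(2), the two have the same rank. Therefore
$$
\chi(\mathcal S)\leq\chi(\mathcal E_q),\qquad
\rk\mathcal S=q\rk\mathcal E_q=q^d(m-\gamma)^nV/n!+o(q^d).
$$
Define $y$ by $\limsup\chi(\mathcal E_q)/q^d=y\,(m-\gamma)^nV/n!$, and put
$$
y_0=\frac{M^d}{dVm^n},\qquad y_+=\frac{(M+G)^d}{dV(m+\gamma)^n}\;.
$$
We claim that $y\leq2y_0-y_+$. We may assume $y>-\infty$. Since
$\chi\leq h^0$ on $B$, for every real $\tau$ we have
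$$
\vol(M-G+\tau F)\geq dV(m-\gamma)^n(y+\tau).
$$
Take $s\gg0$, and put $\tau_-=(m-\gamma)s-y$ and $\tau_+=(m+\gamma)s-y_+$.
The classes $M\pm G+\tau_\pm F$ have volume at least $dV(m\pm\gamma)^ds$.
For the plus sign this is because the class is nef. Their sum is also nef,
with volume $dV(2m)^n(2y_0+\tau_++\tau_-)$. The function $\vol^{1/d}$ is
superadditive on big classes (\cite[Corollary 4.12]{LM}), so this volume is
at least $dV(2m)^ds$. This proves the claim.

We have
$2(1-\gamma/m)^n-\big(\frac{m-\gamma}{m+\gamma}\big)^n=1+O(m^{-2})$. So
expanding the claim gives
\begin{equation}\label{sub}
\limsup\frac{\chi(\mathcal S)}{q^d}\leq
\frac{M^d}{d!}-\frac{G\cdot M^n}{n!}+O(m^{n-1}).
\end{equation}

\emph{The quotient.} Filter $\mathcal Q$ by the order $j<q$ of vanishing
along $\Sigma$. By Lemma \ref{monomials}(3), only the $(q+1)/2$ even values
of $j$ occur. The $j$-th piece embeds in
$\Fr_*\pi_*\SO_\Sigma(qM+(q-1)dA-j\Sigma)$. Twist by $mT$ times the point
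$0$, and use that $dA+j\Sigma$ is base point free. We find
$$
\chi(\mathcal Q)+mT\rk\mathcal Q\leq
\frac{q+1}{2}\,h^0\big(\Sigma,\,q(M+mTF+dA)\big).
$$
The divisor $mP'-M$ is effective and contains no component of $\Sigma$,
and $mP'+mTF+dA$ is nef. So, after division by $q^d$, the upper limit of
the right hand side is at most
$$
\frac{(mP'+mTF+dA)^n\cdot\Sigma}{2\,n!}
=\frac{m^n\,P'^n\cdot\Sigma}{2\,n!}
+\frac{Tm^nV(\gamma-\lambda/2)}{(n-1)!}+O(m^{n-1}).
$$
Here we used $\Sigma|_X\sim_\QQ(2\gamma-\lambda)L$. By Riemann-Roch on $X$,
\begin{equation}\label{Nm}
N_m=\frac{m^nV}{n!}\Big(1-\frac{n\lambda}{2m}+O(m^{-2})\Big),
\end{equation}
and therefore
$$
\lim\frac{\rk\mathcal Q}{q^d}=N_m-\frac{(m-\gamma)^nV}{n!}
=\frac{m^{n-1}V(\gamma-\lambda/2)}{(n-1)!}+O(m^{n-2}).
$$
The terms with $T$ cancel. Add the resulting bound to \eqref{sub}, and use
\eqref{split} and $G-\Sigma/2=K_\Y/2$. We obtain
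$$
\chi(\mathcal W)\leq\frac{m^dP^d}{d!}-\frac{m^n}{2\,n!}
\Big(K_\Y\cdot P^n-\Sigma\cdot(P'^n-P^n)\Big)+O(m^{n-1}).
$$

\emph{The height.} Since $\X$ is normal,
$$
\chi(\pi_*(m\LL))=\frac{m^d\LL^d}{d!}-\frac{m^n}{2\,n!}K_\Y\cdot\LL^n+O(m^{n-1}),
$$
and $[R_m:W]=\chi(\pi_*(m\LL))-\chi(\mathcal W)$. The cycle $P^n-\LL^n$ is
supported over $0$, where $K_\Y\sim_\QQ\lambda\LL+\Delta_\Y$. Also
$\Delta_\Y\cdot\LL^n=0$. Hence
$$
K_\Y\cdot(P^n-\LL^n)=\Delta_\Y\cdot P^n+\lambda V\big(I-(n+1)e\big).
$$
Divide the resulting lower bound for $[R_m:W]$ by $N_m$, using \eqref{Nm}.
This adds $n\lambda e$ to the bound for $2h$, and gives the statement.
\end{proof}

\begin{cor}\label{main}
Fix $l$, $w_0$ and $\eta>0$. For $m\gg0$, every admissible lattice
$W\subset R_m$ with $w(W)\leq w_0$ admits a smooth model $\Y$, on which
$D_l$ is defined, such that
$$
2h(W)\geq\frac{\Delta_\Y\cdot P^n}{V}+\lambda\big(I(D)-e(D)\big)-\eta .
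$$
\end{cor}

\begin{proof}
By Corollary \ref{bounds}, $e(D)$ is bounded. So the ideals $\fa_l$ form a
bounded family. Stratify its base and resolve over each stratum. We find a
bounded family of polarized models $(\Y,A)$ on which these ideals become
invertible.

Now take $D'=D_{l'}$ for a second integer $l'$. We have
$$
\Sigma\cdot(P'^n-P^n)=\sum_{j=0}^{n-1}(D-D')\cdot\Sigma\cdot P'^j\cdot P^{n-1-j}.
$$
By Lemmas \ref{approx}(2) and \ref{hodge}(3), we can fix $l'$ so large that
this is at most $V\eta/2$ for all our lattices. Lemma \ref{approx}(3) then
provides $T$, and Proposition \ref{sharp} applies.
\end{proof}

\begin{thm}\label{lower}
Fix $w_0$ and $\eta>0$. For $m\gg0$, every admissible lattice
$W\subset R_m$ with $w(W)\leq w_0$ satisfies
$$
2h(W)\geq(\delta+\lambda)\big(I(D)-e(D)\big)-\eta .
$$
\end{thm}

\begin{proof}
Apply Lemma \ref{delta} to $D_l$ and intersect with $P^n$. Since
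$e(D_l)\leq e(D)$, Lemma \ref{approx}(2) gives
$$
\frac{\Delta_\Y\cdot P^n}{V}\geq\delta\Big(I-e-\frac{C(1+e)}{l}\Big).
$$
Choose $l$ large and use Corollary \ref{main} with $\eta/2$.
\end{proof}

\section{The $m$-GIT models stay bounded}

This section is only needed for Theorem B. We assume that $\lambda<0$ and
that $X$ is K-stable. We fix rational numbers
$-\lambda<\delta'<\delta''<\delta(X_{\bar K},L)$.

\begin{lem}\label{generic}
For each $j\gg0$ there is a constant $C(j)$ such that the basis divisor
$\Gamma$ of any $O$-basis of $R_j$ satisfies
$$
a(E)\geq\delta'\ord_E\Gamma-C(j)\ord_EF\qquad\text{for all vertical }E.
$$
\end{lem}

\begin{proof}
Put $c'=\delta'/(jN_j)$ and $c''=\delta''/(jN_j)$. Bases over $\CC[[t]]$
are the arcs of $\operatorname{GL}_{N_j}$. For such a basis let $f$ be the
product of its elements. We compute multiplier ideals on $\Y_0$, over $O$
or its completion.

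For $N\geq0$ put $N'=\lceil(N+1)/(c''-c')\rceil$. Let $\mathcal C_N$ be the
set of bases with $t^N\in\J((f,t^{N'})^{c''})$. This condition depends only
on the basis modulo $t^{N'}$. It is constructible, by resolution in
families. So $\mathcal C_N$ is a cylinder. For $j\gg0$ the ideal
$\J(f^{c''})$ is trivial on the generic fibre, so it contains a power of
$t$. Hence the $\mathcal C_N$ cover the space of arcs. A countable cover by
cylinders has a finite subcover (\cite[Theorem 6.6]{Ba}). So every basis
lies in some $\mathcal C_N$ with $N$ bounded.

For an $O$-basis, Musta\c t\u a's summation theorem
\cite[Theorem 9.5.26]{La} gives
$$
\J\big((f,t^{N'})^{c''}\big)\subset\sum_{b+b'=c''}\J(f^{b})\,\J(t^{N'b'})
\subset\J(f^{c'})+(t^{N+1}).
$$
So $t^N\in\J(f^{c'})$ near the special fibre. By the definition of the
multiplier ideal, this is the required inequality.
\end{proof}

\begin{lem}\label{level}
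Fix $l$ and $\varepsilon>0$. There are arbitrarily large $j$ such that,
for every $m$ and every admissible lattice in $R_m$, there is a lattice
$U\subset H^0(jP_l)$ with
$$
w(U)\leq e(D)+\varepsilon(1+e(D)).
$$
\end{lem}

\begin{proof}
Put $j_1=l+l_0$ and $U_1=H^0(j_1P_l)$. This lattice generates $j_1P_l$. Let
$U_1^k$ be the span of the products of $k$ of its elements. The closure of
$X$ in $\PP(U_1)$ is flat over $O$, with a Hilbert polynomial which depends
only on $l$. So its regularity is bounded. Hence there is $k_0=k_0(l)$ such
that, for $k\geq k_0$, the index $\varphi(k)=[R_{kj_1}:U_1^k]$ is a
difference of two Euler characteristics. It is thus a polynomial in $k$ of
degree at most $n+1$, whose term of degree $n+1$ is
$(kj_1)^{n+1}Ve(D_l)/n!$.

By Lemma \ref{approx}(1) and (3), the values
$\varphi(k_0),\dots,\varphi(k_0+n+1)$ are $O(1+e(D))$, with a constant
depending on $l$. The same is then true of all coefficients of $\varphi$.
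Therefore $w(U_1^k)\leq e(D_l)+O((1+e(D))/k)$. Take $j=kj_1$ with $k$ large.
\end{proof}

\begin{prop}\label{bounded}
There is $w_1$ such that, for $m\gg0$, every weighted basis of $R_m$ with
$h\leq0$ has $w\leq w_1$.
\end{prop}

\begin{proof}
Let $W$ be admissible, and let $\Y$ be a smooth model on which $D_l$ is
defined. By \eqref{basis} and Lemmas \ref{generic} and \ref{level},
$$
\Delta_\Y\geq\delta'\Big(D_l-\big(e+\varepsilon(1+e)\big)F\Big)-C(j)F .
$$
Intersect with $P^n$, and use Lemma \ref{approx}(2) and $I-e\geq e/n$:
$$
\frac{\Delta_\Y\cdot P^n}{V}+\lambda(I-e)\geq
\frac{\delta'+\lambda}{n}\,e-\delta'\Big(\varepsilon+\frac Cl\Big)(1+e)-C(j).
$$
Fix $l$ large, then $\varepsilon$ small, and then $j$. The right hand side
is at least $\beta e-C_2$, where $\beta=(\delta'+\lambda)/2n>0$ and $C_2$
depends neither on $m$ nor on $W$.

Choose an integer $w_1>1+(C_2+3)/\beta$. Suppose that a weighted basis has
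$h\leq0$ and $w>w_1$. Lemma \ref{round}, with $k=1$ and $\theta=w_1/w$,
gives an admissible lattice with $w_1\leq w(W)\leq w_1+1$. Then
$e\geq w_1-1$. For $m\gg0$, Corollary \ref{main} with $\eta=1$ gives
$2\geq2h(W)\geq\beta e-C_2-1>2$. This is a contradiction.
\end{proof}

\section{GIT limits converge to the K-stable limit}

\begin{prop}\label{small}
Assume that $X_0$ is K-stable, and let $\varepsilon>0$. For $m\gg0$, every
weighted basis of $R_m$ with $h\leq0$ has $w<\varepsilon$.
\end{prop}

\begin{proof}
We may take $\varepsilon$ rational. Fix $k$ with
$(\delta+\lambda)(k\varepsilon-1)>3n$. Suppose that $h\leq0$ and
$w\geq\varepsilon$. Lemma \ref{round}, with $\theta=\varepsilon/w$, gives
an admissible lattice $W$ on $\X_k$ with
$k\varepsilon\leq w(W)\leq k\varepsilon+1$. By Corollary \ref{bounds} it
has $I-e\geq(k\varepsilon-1)/n$. The family $\X_k$ does not depend on $m$,
and its special fibre is $X_0$. For $m\gg0$, Theorem \ref{lower} on $\X_k$
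with $\eta=1$ gives $2h(W)>2$. This contradicts admissibility.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Propositions \ref{small} and \ref{bounded} respectively, the weighted
bases with $h\leq0$ have bounded mean weight for $m\gg0$. By Proposition
\ref{git}, $X$ is then Chow semistable and $m$-GIT models exist. They have
$h=-\iota_m(\X)\leq0$. So their mean weights are bounded, and in Theorem A
they tend to zero.

Fix $k$, and apply Lemma \ref{round} with $\theta=1$ to an $m$-GIT model.
We get an admissible lattice $W$ on $\X_k$, with $w(W)$ bounded and
$h(W)\leq1-k\,\iota_m(\X)$. Since $\delta+\lambda\geq0$, Theorem
\ref{lower} gives $\liminf h(W)\geq0$. Hence $\limsup\iota_m(\X)\leq1/k$
for every $k$, and $\iota_m(\X)\to0$.

It remains to prove Theorem A(2). The functions $v\mapsto v(\Theta)$, for
$\Theta$ a vertical $\QQ$-Cartier divisor on a model, are dense among the
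continuous functions on the Berkovich space (see \cite{BFJ}). Fix $\Theta$,
and let $D$ be the divisor of an $m$-GIT model on some $\X_k$. With
$\Omega_j=P^j\cdot\LL^{n-1-j}$ we have
$$
\int v(\Theta)\,d\mu-\ord_{X_0}\Theta
=\frac{\Theta\cdot(P^n-\LL^n)}{kV}
=-\frac{1}{kV}\sum_{j=0}^{n-1}\Theta\cdot D\cdot\Omega_j .
$$
The divisor $\Theta$ is a difference of ample divisors, and lies between
two multiples of $\operatorname{div}(t)$. So $-\Theta^2\cdot\Omega_j/k$ is
bounded by a constant which depends only on $\Theta$. On the other hand,
$$
-\frac1{kV}\sum_jD^2\cdot\Omega_j=I\leq(n+1)e
=(n+1)\Big(w+\frac{\iota_m(\X)}m\Big)\longrightarrow0 .
$$
We conclude by Cauchy-Schwarz.
\end{proof}

The number $\iota_m$ is defined for any normal projective family
$(\X',\LL')$ over $B$ with $\LL'$ ample and generic fibre $(X,L)$, with no
condition on its special fibre. So is the normalized CM degree
$$
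\DF(\X')=\frac1V\Big(K_{\X'/B}\cdot\LL'^n-\frac{n\lambda}{n+1}\,\LL'^{n+1}\Big).
$$
Assume that $X$ is a smooth K-stable Fano variety. By the properness of
the K-moduli space (\cite{LXZ}), after a finite base change there is a
family $(\X,\LL)$ which agrees with $(\X',\LL')$ away from $0$ and has
K-semistable special fibre. We make this base change and normalize.

\begin{cor}\label{cm}
As $m\to\infty$ through sufficiently divisible integers,
$$
2\,\iota_m(\X')\longrightarrow\DF(\X')-\DF(\X).
$$
\end{cor}

\begin{proof}
Let $R'_m=H^0(\X'_O,m\LL')$. This lattice has $P=\LL'$, and
$\iota_m(\X')=\iota_m(\X)+h(R'_m)$ by \eqref{invariants}. Its index is
$\chi(\X,m\LL)-\chi(\X',m\LL')$. Riemann-Roch and \eqref{Nm} give
$2h(R'_m)\to\DF(\X')-\DF(\X)$. Finally $\iota_m(\X)\to0$ by Theorem B.
\end{proof}

\end{document}
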